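\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Yang--Baxter, separability, and linearity]{Yang--Baxter operators, wall separability,\\ and linearity of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the linearity problem for Artin groups of FC type. These are the groups assembled from Artin groups of spherical type by amalgamation along parabolic subgroups.

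We extend Lawrence--Krammer representations of the spherical pieces over finite covers and then bend them. In this way we prove that an Artin group of FC type is linear, hence residually finite, whenever it has no standard parabolic subgroup of type $\mathsf D_4$, $\mathsf F_4$ or $\mathsf H_3$. This includes all triangle-free Artin groups, all even Artin groups of FC type, and all Artin groups of FC type whose spherical pieces are products of braid groups.

For the remaining groups of FC type, we reduce the problem to solving Yang--Baxter equations on finite root systems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Artin groups are defined by the same data as Coxeter groups. Every Coxeter group comes with a faithful linear representation, whereas for most Artin groups even residual finiteness is unknown. To describe the situation we fix some notation. Let $S$ be a finite set and let $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for distinct $s,t\in S$. The associated \emph{Artin group} is
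$$A=\big\langle\, S\ \big|\ \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\,\big\rangle .$$
Adding the relations $s^2=1$ gives the Coxeter group $W$. The \emph{defining graph} has vertex set $S$, and an edge labelled $m_{st}$ whenever $m_{st}<\infty$. A subset $T\subset S$ generates the \emph{standard parabolic subgroups} $A_T\subset A$ and $W_T\subset W$, and $T$ is called \emph{spherical} if $W_T$ is finite.

Following Charney and Davis \cite{CD}, we say that $A$ is of \emph{FC type} if every set of pairwise adjacent vertices is spherical. Such a group is an iterated amalgam of its \emph{spherical pieces} $A_T$. The next theorem collects the earlier results closest to our subject.

\begin{theorem}\label{known}
\
\begin{enumerate}
\item Artin groups of spherical type are linear \cite{Bi,Kr,CW,Di}.
\item Right-angled Artin groups are linear \cite{Hs}. So are Artin groups defined by trees, which are fundamental groups of graph manifolds with boundary \cite{Br,Liu,PW}.
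\item An Artin group is residually finite if it is of FC type and all its labels are even \cite{BMP}, if its graph is a forest \cite{BJP}, or if its graph has no triangle and no $4$-cycle with all labels $2$ \cite{Go}.
\end{enumerate}
\end{theorem}

Residual finiteness is also known for various two-dimensional Artin groups whose graphs contain triangles; see Jankiewicz \cite{Ja}.

\begin{remark}
An amalgam of linear groups need not be residually finite, so Theorem \ref{known} (1) does not propagate formally to groups of FC type. Nor can one rely on compact special cube complexes, since many triangle-free Artin groups are not virtually cocompactly cubulated \cite{HJP}.
\end{remark}

This leads to the following questions.

\begin{question}\label{Q}
Let $A$ be an Artin group of FC type.
\begin{enumerate}
\item Is $A$ linear? Is it at least residually finite?
\item Can a faithful representation of a spherical piece be extended over $A$, after passing to finite-index subgroups?
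\end{enumerate}
\end{question}

Our main result answers Question \ref{Q} (1) when the irreducible spherical pieces are of type $\mathsf A_n$, $\mathsf B_n$ or $\mathsf I_2(m)$. The proof also answers (2) for these pieces.

\begin{theorem}\label{main}
Let $A$ be an Artin group of FC type with no standard parabolic subgroup of type $\mathsf D_4$, $\mathsf F_4$ or $\mathsf H_3$. Then $A$ embeds in $\GL_N(\R)$ for some $N$.
\end{theorem}

\begin{corollary}\label{cor}
The following groups are linear, and therefore residually finite:
\begin{enumerate}
\item all Artin groups with triangle-free defining graph, whatever the labels;
\item all even Artin groups of FC type;
\item all Artin groups of FC type whose spherical pieces are direct products of braid groups.
\end{enumerate}
\end{corollary}

To our knowledge linearity was open for each of these three classes, and residual finiteness was open for the first and the third. We do not settle the excluded types. For them we only obtain a reduction, Theorem \ref{general} below.

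We now outline the proof. Its plan comes from the work of Derbez, Liu and Wang on volumes of representations of $3$-manifold groups \cite{DLW}. They extend a representation of one JSJ piece over a finite cover of the manifold. Away from the piece, the representation is carried by ``corridors'': its value on a loop records how the loop crosses a certain surface, and the rest of the cover contributes nothing. Separability is used to make each corridor surface meet each JSJ torus in at most one component.

In our setting the piece is $A_T$, and the corridors are the walls of the Coxeter group which pass through $W_T$. Crossing such a wall applies an operator that depends only on the wall and the direction of crossing. Crossing any other wall applies the identity. The new feature is that corridors cross one another, so the operators have to satisfy Yang--Baxter equations. We call such a family of operators a \emph{system} (Definition \ref{system}). It determines a representation of the pure subgroup $P_T=\ker(A_T\to W_T)$. Separability provides a finite cover in which two corridors meet in only one component, the one through the piece, and then no further equations arise.

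\begin{theorem}\label{extension}
Let $A$ be of FC type and let $T$ be spherical. There is a finite-index subgroup of $A$ containing $P_T$ to which the representation of $P_T$ defined by any system on $T$ extends.
\end{theorem}

These extensions have large kernels. We use them only to recognize double cosets inside the pieces. Write $T-s$ for $T\setminus\{s\}$.

\begin{definition}\label{test}
Let $T$ be spherical and $s,t\in T$, possibly equal. A \emph{test function} for $(T,s,t)$ is a matrix coefficient $f\colon A\to[0,\infty)$ of a finite-dimensional representation such that
\begin{enumerate}
\item $f(xgy)=f(g)$ for all $x\in A_{S-s}$, $g\in A$ and $y\in A_{S-t}$;
\item $f(1)=0$;
\item $f(g)>0$ for every $g\in A_T\setminus A_{T-s}A_{T-t}$.
\end{enumerate}
\end{definition}

The passage from this local information to a faithful representation is made by the following \emph{bending principle}.

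\begin{theorem}\label{bending}
If $A$ is of FC type and every triple $(T,s,t)$ has a test function, then $A$ embeds in $\GL_N(\R)$ for some $N$.
\end{theorem}

Call a system \emph{faithful} if no non-trivial element of $P_T$ acts unipotently. Test functions can be built from the extension of a faithful system, which gives the general form of our result.

\begin{theorem}\label{general}
If $A$ is of FC type and every irreducible spherical subset of $S$ carries a faithful system, then $A$ embeds in $\GL_N(\R)$ for some $N$.
\end{theorem}

Faithful systems of types $\mathsf A_n$, $\mathsf B_n$ and $\mathsf I_2(m)$ come from the quantum group description of the Lawrence--Krammer representation, due to Jackson and Kerler \cite{JK}, and from the foldings of Crisp \cite{Cr}.

Several other ingredients have earlier sources. Yang--Baxter equations indexed by a root system were studied by Cherednik \cite{Ch}, and they are the relations of the pure virtual Artin groups of \cite{BPT}. The connected intersection property that we need is due to Haglund and Wise \cite{HW3} and Shepherd \cite{She}. Proving faithfulness by bending with an indeterminate and inspecting the top degree goes back to Shalen \cite{Sha}. Arguments of this kind were recently used by Wise for tubular groups and graph manifold groups \cite{Wi2,Wi1}; for graph manifolds see also Wu and Ye \cite{WY}. Those groups act on trees. We bend along intersecting hyperplanes of a cube complex simultaneously, and we prevent cancellation by a positivity argument modelled on the Tits representation of a right-angled Coxeter group.

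Section 3 constructs the systems and proves Theorem \ref{bending}. Sections 4 and 5 prove Theorem \ref{extension}, and Section 6 proves the remaining statements.

\section{Preliminaries}

This section recalls what we need about roots, matrix coefficients and the cubulation of Coxeter groups. Throughout the paper $A$ is of FC type, $\theta\colon A\to W$ is the natural map, and $m_{ss}=1$.

\subsection{Roots}
Our reference is \cite[Chapter 5]{Hu}. The group $W$ acts on the real vector space with basis $\{\alpha_s\}_{s\in S}$ by
$$s(\alpha_t)=\alpha_t+2\cos(\pi/m_{st})\,\alpha_s .$$
The roots are the elements of $\Phi=\{w\alpha_s\}$. For $U\subset S$, the set $\Phi_U=\{w\alpha_s: w\in W_U,\ s\in U\}$ consists of all roots in the span of $\{\alpha_s\}_{s\in U}$. The following fact is usually called Deodhar's lemma.

\begin{lemma}\label{deodhar}
Let $U\subset S$ and $s\in S$. Write $w\in W$ as $ud$, where $u\in W_U$ and $d$ is the shortest element of $W_Uw$. If $w\alpha_s\in\Phi_U$, then $d\alpha_s=\alpha_t$ and $ds=td$ for some $t\in U$. Otherwise $ds$ is the shortest element of $W_Uds$.
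\end{lemma}

\begin{proof}
An element $d$ is shortest in $W_Ud$ exactly when $d^{-1}\alpha_t>0$ for all $t\in U$. The only positive root made negative by $s$ is $\alpha_s$. So either $d\alpha_s=\alpha_t$ for some $t\in U$, or $ds$ is shortest in its coset. In the latter case $W_Uds\ne W_Ud$, so $dsd^{-1}\notin W_U$ and $d\alpha_s\notin\Phi_U$.
\end{proof}

\subsection{Matrix coefficients}
A \emph{matrix coefficient} on $A$ is a linear combination of entries of finite-dimensional complex representations. These functions form an algebra closed under complex conjugation. The left and right translates of any one of them span a finite-dimensional space.

\subsection{The Niblo--Reeves complex}
We use the following results of Niblo and Reeves \cite{NR}, Caprace and M\"uhlherr \cite{CM}, and Haglund and Wise \cite{HW2}, respectively.

\begin{theorem}\label{cubulation}
\
\begin{enumerate}
\item The group $W$ acts properly on a locally finite CAT(0) cube complex $\mathcal C$ whose hyperplanes correspond equivariantly and bijectively to the pairs $\pm\beta$ of roots. Two distinct hyperplanes cross if and only if the corresponding reflections generate a finite group.
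\item The action is cocompact if $W$ has no irreducible affine parabolic subgroup of rank at least $3$.
\item There is a torsion-free finite-index subgroup $F_0\subset W$ such that $F_0\backslash\mathcal C$ is special. In particular, no hyperplane of the quotient crosses itself, and if two of its hyperplanes cross, then any two edges dual to them at a common vertex span a square.
\end{enumerate}
\end{theorem}

In an irreducible affine Coxeter group of rank at least $3$, all the $m_{st}$ are finite. So (2) applies in FC type. We call the hyperplane of $\mathcal C$ corresponding to $\pm\beta$ the \emph{wall} of $\beta$.

\section{Yang--Baxter systems and bending principle}

In this section we define systems, exhibit faithful ones, and prove Theorem \ref{bending}.

\subsection{Systems and their cocycles}
Let $w\in W$, and let $s\ne t$ with $m=m_{st}<\infty$. The \emph{dihedral sequence} of $(w,s,t)$ is the sequence of $m$ roots
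$$\beta_1=w\alpha_s,\quad \beta_2=ws\alpha_t,\quad \beta_3=wst\alpha_s,\quad\ldots,\quad \beta_m=w\alpha_t .$$
They are pairwise non-proportional and lie in one plane. Exchanging $s$ and $t$ reverses the sequence.

\begin{definition}\label{system}
Let $U\subset S$ and let $E$ be a finite-dimensional complex vector space. A \emph{system} on $U$ is a map $\zeta\colon\Phi_U\to\GL(E)$ such that
\begin{equation}\label{YB}
\zeta(\beta_1)\zeta(\beta_2)\cdots\zeta(\beta_m)=\zeta(\beta_m)\cdots\zeta(\beta_2)\zeta(\beta_1)
\end{equation}
for the dihedral sequence of every $(w,s,t)$ with $w\in W_U$ and $s,t\in U$.
\end{definition}

For $w\in W_U$ and a word $g$ in $U^{\pm1}$, define $c(w,g)\in\GL(E)$ by
\begin{equation}\label{cocycle}
\begin{gathered}
c(w,s)=\zeta(w\alpha_s),\qquad c(w,s^{-1})=\zeta(-w\alpha_s)^{-1},\\
c(w,gg')=c(w,g)\,c(w\theta(g),g').
\end{gathered}
\end{equation}
Cancelling $ss^{-1}$ or $s^{-1}s$ does not change $c$. Equation (\ref{YB}) says precisely that the braid relations do not change it either. Since $A_U$ is the Artin group on $U$ \cite{vdL}, we obtain a \emph{cocycle} $c\colon W_U\times A_U\to\GL(E)$. Its restriction $c(1,\cdot)$ to $P_U=A_U\cap\ker\theta$ is a representation. As in the introduction, $\zeta$ is \emph{faithful} if $c(1,g)$ is not unipotent for any $g\in P_U\setminus\{1\}$.

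Let $T$ be spherical, let $\zeta$ be a system on $T$, and let $\Theta$ be the intersection of $\Phi_T$ with a linear subspace. Define $\zeta^\Theta$ to be $\zeta$ on $\Theta$ and the identity elsewhere. A dihedral sequence either lies in $\Theta$ or has at most one term in $\Theta$, so $\zeta^\Theta$ is again a system. Denote its cocycle by $c^\Theta$. The next lemma is a form of the retraction of Godelle and Paris \cite{GP}.

\begin{lemma}\label{forget}
Let $U\subset T$ and $\Theta=\Phi_U$. For every $g\in P_T$ there is $g_U\in P_U$ with $c^\Theta(1,g)=c(1,g_U)$.
\end{lemma}

\begin{proof}
Read a word for $g$ from left to right. Write the image in $W_T$ of the current prefix as $w=ud$, as in Lemma \ref{deodhar}, and let $s^{\pm1}$ be the next letter.

If $w\alpha_s\notin\Phi_U$, this letter contributes the identity to $c^\Theta(1,g)$, and $u$ does not change. Otherwise $w\alpha_s=u\alpha_t$ for some $t\in U$. Then the letter contributes $c(u,t^{\pm1})$, and $u$ becomes $ut$; we record $t^{\pm1}$.

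The recorded word $g_U$ satisfies $c^\Theta(1,g)=c(1,g_U)$. Its image in $W_U$ is the final value of $u$, which is $1$.
\end{proof}

\subsection{Faithful systems}

\begin{proposition}\label{classical}
Every subset of type $\mathsf A_n$, $\mathsf B_n$ or $\mathsf I_2(m)$ carries a faithful system.
\end{proposition}

\begin{proof}
\textbf{Case 1: type $\mathsf A_{n-1}$.} Here $A_T$ is the braid group on $n$ strands. Jackson and Kerler \cite{JK} construct a graded space $V=\bigoplus_{j\ge0}\C v_j$ and an invertible degree-preserving operator $\check R$ on $V\otimes V$, depending on two parameters, with the following properties. Letting the $k$th generator act by $\check R$ on the factors $k,k+1$ defines a representation of the braid group on $V^{\otimes n}$. Its part $E$ of degree $2$, which is finite dimensional, contains the Lawrence--Krammer representation.

We choose the parameters so that the two Lawrence--Krammer parameters are algebraically independent. That representation is then faithful \cite{Bi,Kr}. By Budney \cite{Bu}, we may also arrange that it preserves a definite Hermitian form. Hence no non-trivial braid acts unipotently on $E$.

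Identify $W_T$ with the symmetric group and the roots with the vectors $e_i-e_j$. Let $\Pi_w$ be the permutation of tensor factors given by $w$. Let $R$ be the flip of $V\otimes V$ followed by $\check R$, and let $\zeta(e_i-e_j)\in\GL(E)$ be $R$ applied to the factors $i$ and $j$, in that order. Then $\Pi_w\zeta(\beta)\Pi_w^{-1}=\zeta(w\beta)$, and a generator $s$ acts as $\zeta(\alpha_s)\Pi_s$. It follows that a word $g$ acts as
$$\Pi_w^{-1}\,c(w,g)\,\Pi_{w\theta(g)}\qquad\text{for every } w\in W_T.$$
Thus $c(w,g)$ depends only on the braid $g$, which gives (\ref{YB}). For a pure braid $g$, the operator $c(1,g)$ is the action of $g$. So $\zeta$ is a faithful system.

\medskip\noindent\textbf{Case 2: types $\mathsf B_n$ and $\mathsf I_2(m)$.} Let $T'$ be of type $\mathsf A_{2n-1}$ or $\mathsf A_{m-1}$, respectively. Partition $T'$ into sets $T'_s$, $s\in T$, of commuting generators. In the first case these are the orbits of the diagram symmetry. In the second they are the odd and the even generators. By \cite{Cr}, sending $s$ to the product of $T'_s$ defines an injective homomorphism $\varphi\colon A_T\to A_{T'}$. It induces a homomorphism of Coxeter groups, also denoted by $\varphi$.

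The reflection representation of $W_T$ is a $\varphi(W_T)$-invariant subspace of that of $W_{T'}$. It is the fixed space of the symmetry in the first case, and the Coxeter plane \cite[\S3.17]{Hu} in the second. Orthogonal projection to this subspace sends $\alpha_{s'}$ to a positive multiple of $\alpha_s$ for $s'\in T'_s$.

For $\beta\in\Phi_T$, let $[\beta]$ be the set of roots in $\Phi_{T'}$ projecting to positive multiples of $\beta$. A root in $[\alpha_s]$ is positive and supported on $T'_s$, so $[\alpha_s]=\{\alpha_{s'}:s'\in T'_s\}$. Also $[w\alpha_s]=\varphi(w)[\alpha_s]$. Let $\zeta'$ be the system of Case 1 on $T'$, with cocycle $c'$, and put
$$\zeta(\beta)=\prod_{\beta'\in[\beta]}\zeta'(\beta').$$
The operators in this product act on disjoint pairs of tensor factors, so they commute. By (\ref{cocycle}), $c(w,g)=c'(\varphi(w),\varphi(g))$ for every word $g$. Hence $\zeta$ is a system, and it is faithful because $\varphi$ is injective.
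\end{proof}

\subsection{Bending principle}

\begin{proof}[Proof of Theorem \ref{bending}]
\textbf{Step 1: a kernel.} If $m_{st}=\infty$, put $f_{st}=1$. Otherwise, including the case $s=t$, let $f_{st}$ be the sum of one test function for each $(T,s,t)$ with $T\ni s,t$ spherical. Consider the $A$-set
$$\mathcal H=\bigsqcup_{s\in S}A/A_{S-s}.$$
We call its elements \emph{labels}. We write $h_s$ for the trivial coset of $A_{S-s}$, and say that $gh_s$ has \emph{type} $s$. Let $K_0(h,h')$ be $1$ if $h$ and $h'$ have the same type, and $0$ otherwise. Put
$$K_1(gh_s,g'h_t)=f_{st}(g^{-1}g')+f_{ts}(g'^{-1}g).$$
This is well defined, symmetric, non-negative and $A$-invariant. It vanishes on $(h_s,h_t)$ whenever $m_{st}<\infty$, in particular when $s=t$.

Add to $\mathcal H$ a point $*$ fixed by $A$, with $K_0(*,h)=1$ and $K_1(*,h)=0$. For an indeterminate $z$, put $K=K_0-zK_1$.

\medskip\noindent\textbf{Step 2: the representation.} Let $\mathcal F$ be the real vector space of functions on $\mathcal H\cup\{*\}$ spanned by the constant function $\mathbf 1$ and all $K_0(\cdot,h)$ and $K_1(\cdot,h)$. It is finite dimensional because the $f_{st}$ are matrix coefficients. The group $A$ acts on $\mathcal F$ by translation; call this representation $\pi$. On $\mathcal F\otimes\R[z]$ define
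$$r_h(\phi)=\phi-2\phi(h)\,K(\cdot,h)\qquad(h\in\mathcal H).$$
Since $K(h,h)=1$, each $r_h$ is an involution. Moreover $\pi(g)r_h\pi(g)^{-1}=r_{gh}$, and $r_h$ commutes with $r_{h'}$ if $K(h,h')=0$.

Abbreviate $r_{h_s}$ to $r_s$. Then $r_s$ commutes with $\pi(t)$ for $t\ne s$, and with $r_t$ if $m_{st}<\infty$. For spherical $T$ we may therefore form the involution $r_T=\prod_{s\in T}r_s$. Put
$$\Psi(s)=r_s\,\pi(s)\,r_s .$$
We have $\Psi(s)=r_T\pi(s)r_T$ for all $s\in T$. Each defining relation of $A$ is supported on a spherical pair, so $\Psi$ is a representation of $A$, and
\begin{equation}\label{local}
\Psi(g)=r_T\,\pi(g)\,r_T\qquad\text{for } g\in A_T .
\end{equation}

\medskip\noindent\textbf{Step 3: paths.} We use the $2$-skeleton of the cube complex of \cite{CD}. Its vertices are the cosets $gA_T$ with $T$ spherical. For $s\notin T$ with $T\cup\{s\}$ spherical, an edge joins $gA_T$ to $gA_{T\cup\{s\}}$, and we give it the label $gh_s$. For distinct $s,t\notin T$ with $T\cup\{s,t\}$ spherical, there is a square with vertices $gA_U$, where $T\subset U\subset T\cup\{s,t\}$. The complex is connected. Opposite sides of a square have the same label, and adjacent sides have labels of different types.

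By (\ref{local}), the operator $\Psi(g)r_T\pi(g)^{-1}$ depends only on the vertex $gA_T$. Crossing an edge labelled $h$ multiplies it on the right by $r_h$. So if an edge path from $A_\emptyset$ to $gA_\emptyset$ has labels $h_1,\ldots,h_n$, then
\begin{equation}\label{path}
\Psi(g)\pi(g)^{-1}=r_{h_1}\cdots r_{h_n}.
\end{equation}

We claim:

\smallskip
$(\dagger)$ \emph{Two distinct edges at a common vertex, whose labels satisfy $K_1(h,h')=0$, are adjacent sides of a square.}
\smallskip

We may take the vertex to be $A_T$, and we are free to translate by elements of $A_T$.
\begin{itemize}
\item Suppose the edges lead to $A_{T\cup\{s\}}$ and $A_{T\cup\{t\}}$. Then $m_{st}<\infty$, so $T\cup\{s,t\}$ is spherical by the FC condition, and the square exists.
\item Suppose they lead to a coset of $A_{T-s}$ and to $A_{T\cup\{t\}}$. After translation the first coset is $A_{T-s}$, and the square exists.
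\item In the remaining case we may assume that they lead to $A_{T-s}$ and $gA_{T-t}$, with $g\in A_T$. Then $f_{st}(g)=0$, so $g\in A_{T-s}A_{T-t}$. After translating by an element of $A_{T-s}$ we may take $g=1$. The edges are distinct, so $s\neq t$, and the square exists.
\end{itemize}

\medskip\noindent\textbf{Step 4: the top coefficient.} Let $g\ne1$. Choose a shortest path from $A_\emptyset$ to $gA_\emptyset$, with labels $h_1,\ldots,h_n$, where $n\ge1$. If two consecutive labels satisfy $K_1=0$, then by $(\dagger)$ we can push the path across a square. This exchanges the two labels and gives another shortest path. In particular, the two labels have different types.

A \emph{chain of length $k$} is a sequence $i_0<\cdots<i_k$ with $K_1(h_{i_{j-1}},h_{i_j})>0$ for $1\le j\le k$. We claim that if $i<j$ and $h_i,h_j$ have the same type, then some chain runs from $i$ to $j$.

Suppose not. Let $I$ be the set of indices in $[i,j]$ which can be reached from $i$ by a chain, including $i$ itself. If $k\in[i,j]\setminus I$, then $K_1(h_l,h_k)=0$ for all $l\in I$ with $l<k$. So, taking these $k$ in increasing order, we can move each $h_k$ to the left past all such $h_l$ by exchanges. The last exchange is that of $h_j$ with $h_i$, which is impossible for labels of the same type. This proves the claim. The same shuffling is used in the theory of special cube complexes \cite{HW1}.

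Expanding the product of reflections gives
$$(r_{h_1}\cdots r_{h_n}\mathbf 1)(*)-1=\sum_{k\ge0}\ \sum_{i_0<\cdots<i_k}(-2)^{k+1}\prod_{j=1}^{k}K(h_{i_{j-1}},h_{i_j}).$$
Substitute $K=K_0-zK_1$ and expand again. Let $d$ be the greatest length of a chain. In a non-zero term, each factor $K_0$ can be replaced by a chain of positive length, by the claim. So a non-zero term containing a factor $K_0$ has degree less than $d$ in $z$. The coefficient of $z^d$ is therefore
$$-2^{d+1}\sum_{\text{chains of length }d}\ \prod_{j=1}^{d}K_1(h_{i_{j-1}},h_{i_j})\ <\ 0 .$$
Since $\pi(g)\mathbf 1=\mathbf 1$, equation (\ref{path}) shows that $\Psi(g)\mathbf 1\ne\mathbf 1$. Hence $\Psi$ is faithful.

Finally, in a basis of $\mathcal F$ the entries of $\Psi(A)$ lie in $k[z]$ for some finitely generated field $k\subset\R$. Replace $z$ by a real number transcendental over $k$.
\end{proof}

\section{Walls and separability}

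Fix a spherical subset $T$. In this section we find a finite-index subgroup of $W$ whose translates of the walls of $\Phi_T$ cross only as they do in $\Phi_T$.

\subsection{A congruence subgroup}
Let $\mathcal O$ be the ring generated by the algebraic integers $2\cos(\pi/m_{st})$. It is a finitely generated abelian group. The module $L=\bigoplus_s\mathcal O\alpha_s$ is preserved by $W$ and contains $\Phi$. We write $\equiv$ for congruence modulo $pL$, where the integer $p$ is chosen so that:
\begin{enumerate}
\item[(P1)] distinct roots of $\Phi_T$ are not congruent;
\item[(P2)] no non-zero coordinate of a root of $\Phi_T$ lies in $p\mathcal O$;
\item[(P3)] if $\beta$ and $\beta'$ have distinct walls, dual to edges of $\mathcal C$ with a common vertex, then $\beta\not\equiv\beta'$.
\end{enumerate}
By cocompactness and local finiteness, there are only finitely many $W$-orbits of pairs in (P3). So every sufficiently large $p$ will do.

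Let $F$ be the subgroup of $F_0$ acting trivially on $L/pL$, and let $X=F\backslash\mathcal C$. This compact cube complex has the following two properties, by (P3) and Theorem \ref{cubulation} (3), respectively.
\begin{enumerate}
\item[(X1)] Distinct edge-ends at a vertex are dual to distinct hyperplanes.
\item[(X2)] If two hyperplanes cross, any two edges dual to them at a common vertex span a square.
\end{enumerate}

\subsection{Virtually connected intersections}

\begin{proposition}\label{connected}
There is a finite-index subgroup $\Lambda\subset F$ with the following property. If $\gamma,\gamma'\in\Phi_T$, $\beta\in\Lambda\gamma$, $\beta'\in\Lambda\gamma'$, and the walls of $\beta$ and $\beta'$ cross, then $(\beta,\beta')=(\mu\gamma,\mu\gamma')$ for a single $\mu\in\Lambda$.
\end{proposition}

This is an instance of the virtual connected intersection theorem \cite{HW3,She}. We include the proof, in Shepherd's language of imitators.

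\begin{proof}
The walls of $\Phi_T$ cross pairwise, so they are dual to the edges of a cube. Let $\tilde o$ be a vertex of this cube and let $o$ be its image in $X$. All paths in $X$ below are edge paths starting at $o$.

For $\gamma\in\Phi_T$, call a hyperplane of $X$ \emph{$\gamma$-admissible} if it equals or crosses the image of the wall of $\gamma$. A \emph{$\gamma$-path} is a path crossing only $\gamma$-admissible hyperplanes. By (X1) and (X2), a path is a $\gamma$-path if and only if its lift starting at $\tilde o$ stays in the carrier of the wall of $\gamma$.

Given a path $a$, define its \emph{imitation} $I_\gamma(a)$ step by step. When $a$ crosses a hyperplane $k$, the imitation crosses $k$ as well, provided that $k$ is $\gamma$-admissible and that there is an edge dual to $k$ at the current vertex of the imitation. That edge is unique by (X1). Otherwise the imitation waits. We record three facts.
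\begin{enumerate}
\item $I_\gamma(a)$ is a $\gamma$-path, and it equals $a$ if $a$ is a $\gamma$-path.
\item If $a$ is a $\gamma'$-path, so is $I_\gamma(a)$.
\item Paths homotopic relative to their endpoints have homotopic imitations.
\end{enumerate}
The first two are immediate. For (3), a backtrack is imitated by a backtrack or by waiting. It remains to consider crossing two intersecting hyperplanes $k,k'$ in either order, and we may assume that both are admissible. If the current vertex has edges dual to both, these span a square. If it has an edge dual to $k$ only, then by (X2) the other end of that edge has no edge dual to $k'$ either, so both orders give the same path. If it has neither, the imitation waits in both cases.

For a sequence $\sigma=(\gamma_1,\ldots,\gamma_j)$ of distinct elements of $\Phi_T$, possibly empty, put $I_\sigma=I_{\gamma_j}\circ\cdots\circ I_{\gamma_1}$. The \emph{state} of $a$ is the family of endpoints of all the paths $I_\sigma(a)$. There are finitely many states. The state after appending an edge depends only on the previous state and the edge, and by (3) the state is a homotopy invariant. So the states of paths are the vertices of a connected finite cover $\Lambda\backslash\mathcal C$ of $X$, based at the image of $\tilde o$.

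Now let $\beta=\lambda\gamma$ and $\beta'=\lambda'\gamma'$, with $\lambda,\lambda'\in\Lambda$, and let $y$ be a vertex of a square in which their walls cross. Join $\tilde o$ to $\lambda^{-1}y$ in the carrier of the wall of $\gamma$, and to $\lambda'^{-1}y$ in that of $\gamma'$. These paths project to a $\gamma$-path $a$ and a $\gamma'$-path $b$ with the same state. The path $b'=I_\gamma(b)$ is both a $\gamma$-path and a $\gamma'$-path. We check that it has the same state as $a$.

If $\sigma$ does not contain $\gamma$, then $I_\sigma(b')=I_{(\gamma,\sigma)}(b)$ has the same endpoint as $I_{(\gamma,\sigma)}(a)=I_\sigma(a)$. If $\sigma$ contains $\gamma$, then by (1) and (2) deleting $\gamma$ from $\sigma$ changes neither $I_\sigma(a)$ nor $I_\sigma(b')$, and we are back in the first case.

Therefore the lift of $b'$ ends at $\mu^{-1}y$ for some $\mu\in\Lambda$, and $y$ lies in the carriers of the walls of $\mu\gamma$ and $\mu\gamma'$. Since $\mu\gamma\equiv\gamma\equiv\beta$, condition (P3) gives $\mu\gamma=\pm\beta$. The sign is $+$ by (P1). In the same way $\mu\gamma'=\beta'$.
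\end{proof}

\section{Virtual extension of representations}

In this section we prove Theorem \ref{extension}, and we determine which corridors are met by the other parabolic subgroups. We keep $T$ and $\Lambda$ as in Section 4.

\subsection{Colored roots}
We say that a root $\beta$ has \emph{color} $\gamma\in\Phi_T$ if $\beta\in\Lambda\gamma$. In that case $\beta\equiv\gamma$, so the color is unique by (P1). Roots outside $\Lambda\Phi_T$ are \emph{uncolored}.

\begin{lemma}\label{colors}
Let $u\in W_T$ and $s\in T$. If a root in $\Lambda u\Phi_{S-s}$ is colored, then its color lies in $u\Phi_{T-s}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the color. Then $u^{-1}\gamma\in\Phi_T$ is congruent to a root of $\Phi_{S-s}$, so its $\alpha_s$-coordinate lies in $p\mathcal O$. By (P2) this coordinate is zero.
\end{proof}

\subsection{Constructing the extension}

\begin{proposition}\label{extend}
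Let $\zeta$ be a system on $T$. Extend it to $\Phi$ by assigning $\zeta(\gamma)$ to every root of color $\gamma$, and the identity to every uncolored root. The result is a system on $S$.
\end{proposition}

\begin{proof}
Consider the dihedral sequence $\beta_1,\ldots,\beta_m$ of some $(w,s,t)$. If at most one term is colored, (\ref{YB}) is trivial.

Suppose that two terms are colored. Their walls cross, so by Proposition \ref{connected} there is $\mu\in\Lambda$ such that $\mu^{-1}$ carries both into $\Phi_T$. These two terms span the plane of the sequence. Hence all the roots $\mu^{-1}\beta_i$ lie in the span of $\Phi_T$, and so in $\Phi_T$.

Write $\mu^{-1}w=ud$, with $u\in W_T$ and $d$ shortest in $W_Td$. By Lemma \ref{deodhar} there are $s',t'\in T$ with $d\alpha_s=\alpha_{s'}$ and $d\alpha_t=\alpha_{t'}$. Then $d$ conjugates $(s,t)$ to $(s',t')$. It follows that $m_{s't'}=m$, and that the colors $\mu^{-1}\beta_1,\ldots,\mu^{-1}\beta_m$ form the dihedral sequence of $(u,s',t')$. So (\ref{YB}) holds because $\zeta$ is a system on $T$.
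\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
The extended system is $\Lambda$-invariant, so its cocycle $c(w,g)$ depends on $w$ only through the coset $\Lambda w$. By (\ref{cocycle}), $c(1,\cdot)$ is a representation of $\theta^{-1}(\Lambda)$. This subgroup has finite index in $A$ and contains $P_T$. On $P_T$ the representation is the given one, since every root of $\Phi_T$ is its own color.
\end{proof}

\begin{remark}\label{coefficients}
For $g\in A$, form the block matrix indexed by $\Lambda\backslash W$ whose $(\Lambda w,\Lambda w')$ block is $c(w,g)$ if $\Lambda w\theta(g)=\Lambda w'$, and $0$ otherwise. By (\ref{cocycle}) this defines a representation of $A$. The same holds for the inverse transpose of $c$, and for the trivial cocycle. Consequently, for fixed $w$ and $w'$, the entries of $c(w,g)^{\pm1}$ and the indicator function of the condition $w\theta(g)\in\Lambda w'$ are matrix coefficients on $A$.
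\end{remark}

\section{Double coset computation}

In this section we build test functions from the extended systems and finish the proofs.

\subsection{Existence of test functions}

\begin{proposition}\label{tests}
If a spherical subset $T$ carries a faithful system, then $(T,s,t)$ has a test function for all $s,t\in T$.
\end{proposition}

\begin{proof}
We first associate a function to any system $\zeta\colon\Phi_T\to\GL(E)$ and any $u\in W_T$. Put
$$\Theta_1=\Phi_{T-s},\qquad \Theta_2=u\Phi_{T-t},\qquad \Theta_0=\Theta_1\cap\Theta_2 .$$
Extend $\zeta$ and the three systems $\zeta^{\Theta_i}$ to $S$ by Proposition \ref{extend}, and let $c$ and $c_i$ be the cocycles of the extensions. Define
$$\delta(w,g)=c(w,g)\,c_2(w,g)^{-1}\,c_0(w,g)\,c_1(w,g)^{-1}.$$
This expression is modelled on the description of a double coset by two commuting retractions; compare \cite[\S9]{HW1}.

Let $w\in\Lambda W_{S-s}$ and $x\in A_{S-s}$. All roots occurring in the computation of $c(w,x)$ lie in $\Lambda\Phi_{S-s}$. By Lemma \ref{colors} their colors lie in $\Theta_1$. Thus $c(w,x)=c_1(w,x)$ and $c_2(w,x)=c_0(w,x)$, and (\ref{cocycle}) gives
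\begin{equation}\label{left}
\delta(w,xg)=c(w,x)\,\delta(w\theta(x),g)\,c(w,x)^{-1}.
\end{equation}
Similarly, let $w'=w\theta(g)\in\Lambda uW_{S-t}$ and $y\in A_{S-t}$. The colors occurring in $c(w',y)$ lie in $\Theta_2$. Thus $c(w',y)=c_2(w',y)$ and $c_1(w',y)=c_0(w',y)$, and
\begin{equation}\label{right}
\delta(w,gy)=\delta(w,g).
\end{equation}

For $B\in\GL(E)$ put
$$\nu(B)=\sum_{k=1}^{\dim E}\big|\tr B^k-\dim E\big|^2 .$$
This is a non-negative class function. By Newton's identities, it vanishes exactly on unipotent elements. Define
$$f_{\zeta,u}(g)=\sum_{\Lambda w}\nu\big(\delta(w,g)\big),$$
where the sum runs over the cosets $\Lambda w\subset\Lambda W_{S-s}$ such that $w\theta(g)\in\Lambda uW_{S-t}$.

By Remark \ref{coefficients}, $f_{\zeta,u}$ is a matrix coefficient. It is left $A_{S-s}$-invariant by (\ref{left}), because right multiplication by $\theta(x)$ permutes the cosets in $\Lambda W_{S-s}$. It is right $A_{S-t}$-invariant by (\ref{right}). It vanishes at $1$, because $\delta(w,1)$ is the identity.

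Now let $\zeta$ be a faithful system. Let $\epsilon$ be the one-dimensional system with $\epsilon(\pm\alpha_s)=-1$ and all other values $1$. The function
$$f=f_{\zeta,1}+\sum_{u\in W_T}f_{\epsilon,u}$$
satisfies conditions (1) and (2) of Definition \ref{test}. To verify (3), let $g\in A_T\setminus A_{T-s}A_{T-t}$. By invariance, we may assume that $u=\theta(g)$ is the shortest element of $W_{T-s}uW_{T-t}$. For this $u$, the coset $\Lambda\cdot1$ occurs in the sums defining $f_{\zeta,u}(g)$ and $f_{\epsilon,u}(g)$.

\medskip\noindent\textbf{Case 1: $u\ne1$.} By minimality, a reduced word for $u$ begins with $s$, so $u^{-1}\alpha_s<0$. Minimality also implies that $u$ sends positive roots of $\Phi_{T-t}$ to positive roots. Hence $\alpha_s\notin\Theta_2$, and clearly $\alpha_s\notin\Theta_1$. For the system $\epsilon$, the cocycles $c_0,c_1,c_2$ are therefore trivial. Since $u^{-1}\alpha_s<0$, any word for $g$ in $T^{\pm1}$ crosses the wall of $\alpha_s$ an odd number of times. So $\delta(1,g)=-1$ and $f_{\epsilon,u}(g)>0$.

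\medskip\noindent\textbf{Case 2: $u=1$.} Now $g\in P_T$, $\Theta_2=\Phi_{T-t}$ and $\Theta_0=\Phi_{T\setminus\{s,t\}}$. Apply Lemma \ref{forget} to $\zeta$. It gives $g_1\in P_{T-s}$, $g_2\in P_{T-t}$ and $g_0\in P_{T\setminus\{s,t\}}$ with $c_i(1,g)=c(1,g_i)$. Hence
$$\delta(1,g)=c\big(1,\ g\,g_2^{-1}g_0\,g_1^{-1}\big).$$
The element $gg_2^{-1}g_0g_1^{-1}\in P_T$ is non-trivial, since otherwise $g=g_1g_0^{-1}g_2$ would lie in $A_{T-s}A_{T-t}$. As $\zeta$ is faithful, $\delta(1,g)$ is not unipotent. So $f_{\zeta,1}(g)>0$.
\end{proof}

\subsection{Linearity}

\begin{proof}[Proof of Theorem \ref{general}]
Let $T$ be spherical, with irreducible components $T_i$, and let $\zeta_i\colon\Phi_{T_i}\to\GL(E_i)$ be faithful systems. Let $\beta\in\Phi_{T_i}$ act on $\bigoplus_jE_j$ by $\zeta_i(\beta)$ on $E_i$ and trivially on the other summands. This is a system on $T$, because operators from different components commute. It is faithful because $P_T=\prod_iP_{T_i}$. Proposition \ref{tests} now provides all test functions, and Theorem \ref{bending} applies.
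\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An irreducible finite Coxeter system which is not of type $\mathsf A_n$, $\mathsf B_n$ or $\mathsf I_2(m)$ is of type $\mathsf D_n$ with $n\ge4$, $\mathsf E_6$, $\mathsf E_7$, $\mathsf E_8$, $\mathsf F_4$, $\mathsf H_3$ or $\mathsf H_4$. Each of these contains $\mathsf D_4$, $\mathsf F_4$ or $\mathsf H_3$. So the theorem follows from Proposition \ref{classical} and Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), a set of pairwise adjacent vertices has at most two elements, so it is spherical and is not of an excluded type. In (2) no label equals $3$, whereas each excluded type has such a label. In (3) all irreducible spherical subsets are of type $\mathsf A_n$. Theorem \ref{main} applies in each case. Finitely generated linear groups are residually finite by Mal'cev's theorem.
\end{proof}

\section{Conclusions}

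The argument divides the linearity problem into two independent parts. The global part, consisting of the virtual extension and the bending, works for every Artin group of FC type. The local part concerns one finite root system at a time. We have solved it only where the Lawrence--Krammer representation of a braid group can be used.

Two problems remain.

\begin{problem}
Do the root systems of types $\mathsf D_n$, $\mathsf E_6$, $\mathsf E_7$, $\mathsf E_8$, $\mathsf F_4$, $\mathsf H_3$ and $\mathsf H_4$ carry faithful systems?
\end{problem}

By Theorem \ref{general}, a positive answer would make every Artin group of FC type linear. The representations of \cite{CW,Di} are faithful, but we do not know how to obtain them from operators attached to single roots.

\begin{problem}
For the groups in Theorem \ref{main}, bound the dimension of a faithful representation in terms of the defining graph. Are these groups linear over $\Z$?
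\end{problem}

The dimension in our construction depends on the indices of the subgroups $\Lambda$, which we have not estimated.

\end{document}
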